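\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}{Claim}[section]
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}

\title{$C^2$ Sums of Squares in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given a nonnegative function $f\in C^4(\R^n)$, can we write $f$ as a finite sum of squares of $C^2$ functions? The answer is known to be yes for $n=1$ and no for $n\ge4$. We settle the two remaining dimensions: the answer is yes for $n=2$, and no for $n=3$, even for $f\in C^\infty$. In the plane the number of squares is an absolute constant, and nonnegative $C^{4,\alpha}$ functions are sums of squares of $C^{2,\theta\alpha}$ functions for an absolute $\theta>0$, which cannot exceed $1/4$. It follows that for $m\ge2$, all nonnegative $C^{2m}(\R^n)$ functions are sums of squares of $C^m$ functions in exactly the cases that Hilbert found for polynomials.
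\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Omega\subset\R^n$ be open, let $m\ge0$ be an integer, and let $0<\alpha\le1$. The space $C^m(\Omega)$ consists of the functions with continuous derivatives through order $m$, and $C^{m,\alpha}(\Omega)$ of those whose $m$-th derivatives are locally H\"older continuous with exponent $\alpha$. All sums of squares in this paper are finite.

We study the following question.

\begin{problem}\label{prob.C4}
Let $f\in C^4(\R^n)$ be nonnegative. Are there $g_1,\dots,g_N\in C^2(\R^n)$ such that $f=g_1^2+\dots+g_N^2$?
\end{problem}

Problem \ref{prob.C4} has its origin in the work of Fefferman and Phong \cite{FP} on lower bounds for pseudodifferential operators. Their argument shows, in every dimension, that a nonnegative $C^{3,1}$ function is a sum of squares of $C^{1,1}$ functions. See Guan \cite{G}, who applied this to degenerate Monge--Amp\`ere equations, and Tataru \cite{T}. The second derivatives obtained in this way are locally bounded, but in general discontinuous.

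Problem \ref{prob.C4} is the first case of a broader question.

\begin{problem}\label{prob.Cm}
For which $n\ge1$ and $m\ge2$ is every nonnegative function in $C^{2m}(\R^n)$ a sum of squares of functions in $C^m(\R^n)$?
\end{problem}

The polynomial analogue was solved by Hilbert \cite{H}. For $m\ge2$, all nonnegative polynomials of degree at most $2m$ on $\R^n$ are sums of squares of polynomials if and only if $n=1$ or $(n,m)=(2,2)$.

Bony \cite{B} proved that a nonnegative $C^{2m}$ function on an interval is a sum of two squares of $C^m$ functions. He also gave a positive answer to Problem \ref{prob.C4} for $n=2$ under the extra assumption that $\nabla^4f$ vanishes wherever $f$ and $\nabla^2f$ do. Bony, Broglia, Colombini and Pernazza \cite{BBCP} showed that the answer is negative for $n\ge4$. More recently, Korobenko and Sawyer \cite{KS} obtained squares of $C^{2,\delta}$ functions under pointwise inequalities between $f$ and its derivatives. Marteau-Ferey, Bach and Rudi \cite{MBR} treated functions whose Hessian is suitably nondegenerate along the zero set, and MacDonald \cite{M} studied the number of squares needed in H\"older classes. To our knowledge, Problem \ref{prob.C4} has remained open for $n=2$ and $n=3$, even for $f\in C^\infty$.

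Our first theorem removes Bony's assumption.

\begin{theorem}\label{thm.main}
There is an absolute constant $N$ such that the following hold with $\theta=1/1680$. Let $\Omega\subset\R^2$ be open, and let $f\ge0$ on $\Omega$.
\begin{enumerate}[(A)]
\item If $f\in C^4(\Omega)$, then $f$ is a sum of $N$ squares of functions in $C^2(\Omega)$.
\item If $f\in C^{4,\alpha}(\Omega)$, then $f$ is a sum of $N$ squares of functions in $C^{2,\theta\alpha}(\Omega)$.
\end{enumerate}
\end{theorem}

Both parts come from one scale-invariant estimate. By a \underline{modulus} we mean a continuous, concave, nondecreasing function $\omega:[0,\infty)\to[0,\infty)$ that vanishes at $0$ and nowhere else. We consider $f\in C^4(\R^n)$ and a modulus $\omega\le1$ such that
\begin{equation}\label{hyp}
f\ge0,\qquad|\nabla^4f|\le1,\qquad|\nabla^4f(z)-\nabla^4f(z')|\le\omega(|z-z'|)\quad\text{on }\R^n.
\end{equation}

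\begin{theorem}\label{thm.quant}
There are absolute constants $N$ and $C$ such that the following holds with $\theta=1/1680$. Let $n\in\{1,2\}$, and let $f$ satisfy \eqref{hyp}. Then there exists $g\in C^2(\R^n,\R^N)$ such that
\begin{enumerate}[(A)]
\item $|g|^2=f$, and
\item $|\nabla^2g|\le C$ and $|\nabla^2g(z)-\nabla^2g(z')|\le C\omega(|z-z'|)^\theta$ for all $z,z'\in\R^n$.
\end{enumerate}
\end{theorem}

The next theorem limits what can be asked beyond this.

\begin{theorem}\label{thm.examples}
\begin{enumerate}[(A)]
\item There is a nonnegative $f\in C^\infty(\R^3)$ that is not a sum of squares of $C^2$ functions on any neighborhood of $0$.
\item There is a nonnegative $f\in C^\infty(\R^2)$ that is not a sum of squares of $C^3$ functions on any neighborhood of $0$.
\item Let $s=m+\alpha\in(4,8)$. There is a nonnegative $f\in C^{m,\alpha}(\R^2)$ that is not a sum of squares of $C^{2,\beta}$ functions on any neighborhood of $0$, for any $\beta$ with $(s-4)/4<\beta\le1$.
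\end{enumerate}
\end{theorem}

By (C), the best exponent $\theta$ in Theorem \ref{thm.main} is at most $1/4$. We do not determine it. Thus, in contrast with the Fefferman--Phong theorem, one cannot keep half of the regularity of $f$. Problem \ref{prob.Cm} now has the same answer as its polynomial analogue.

\begin{theorem}\label{thm.class}
Let $n\ge1$ and $m\ge2$. The following are equivalent.
\begin{enumerate}[(A)]
\item Every nonnegative $f\in C^{2m}(\R^n)$ is a sum of squares of $C^m$ functions.
\item Every nonnegative $f\in C^\infty(\R^n)$ is a sum of squares of $C^m$ functions.
\item Either $n=1$ or $(n,m)=(2,2)$.
\end{enumerate}
\end{theorem}

Here is an informal outline of the proof of Theorem \ref{thm.quant}. Fefferman and Phong cover the space by Calder\'on--Zygmund cubes, solve $|g_i|^2=f$ on each cube by the implicit function theorem and induction on the dimension, and write $f=\sum|\phi_ig_i|^2$ with $\sum\phi_i^2=1$. Near a zero of order exactly four the cubes become arbitrarily small, and $\nabla^2(\phi_ig_i)$ oscillates by a fixed amount on each of them.

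To remove this oscillation we use the scheme by which Fefferman, Jiang and Luli \cite{FJL} solve the $C^2$ interpolation problem with range restriction, building on Fefferman and Klartag \cite{FK}. One first selects Whitney-compatible \emph{transition jets}. One then solves each local problem close to its transition jet, by flattening a hypersurface and lowering the dimension. Finally one takes a convex combination, which respects the range restriction. For us the restriction is $|g|\le\sqrt f$, and the defect of the convex combination $\bar g=\sum\phi_i^2g_i$ is a variance:
\begin{equation}\label{variance}
f-|\bar g|^2=\sum_i|\phi_i\,(g_i-\bar g)|^2 .
\end{equation}
The cutoffs now multiply differences of local solutions, and these are small.

Our transition jets come from Hilbert's theorem. They are far from unique, so we choose them only at well-separated points where $f$ is most degenerate. These points resemble the keystone squares of Israel \cite{I}. In the plane, two such points force $f$ to be close to the fourth power of an affine function, and then the choice is essentially unique. In $\R^3$ this mechanism breaks down, which leads to Theorem \ref{thm.examples}(A).

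Sections \ref{sec.poly}--\ref{sec.proof} contain the proofs of Theorems \ref{thm.main} and \ref{thm.quant}. Theorems \ref{thm.examples} and \ref{thm.class} are proved in Section \ref{sec.examples}.

\section{Notations}

Until Section \ref{sec.examples} we have $n\le2$. We write $z=(x,y)$ with $x\in\R^{n-1}$ and $y\in\R$; when $n=1$, the variable $x$ is absent. Vectors and tensors carry Euclidean norms. The open ball with center $z$ and radius $r$ is $B(z,r)$, and $B:=B(0,1)$. The letters $c,C$, etc., denote positive \underline{controlled constants}. They are absolute, except that in statements with a parameter $A$ they may depend on $A$.

A \underline{root} of $f$ on an open set $U$ is a map $g\in C^2(U,\R^N)$ with $|g|^2=f$. We regard $\R^N$ as a subspace of $\R^{N+1}$ by appending a zero. Whenever we assert that a root exists, it is part of the assertion that $N$ is controlled.

If $\tau$ is a modulus, then so is $\tau^\vartheta$ for $0<\vartheta\le1$, and concavity gives
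\begin{equation}\label{concave}
\tau(Lt)\le L\tau(t)\quad\text{for }L\ge1 .
\end{equation}
For $r>0$, we let $\norm{u}_{k,\tau,r,U}$ be the least $M$ such that, for all $z,z'\in U$,
\[
|\nabla^ju(z)|\le Mr^{k-j}\tau(r)\quad(0\le j\le k),\qquad|\nabla^ku(z)-\nabla^ku(z')|\le M\tau(|z-z'|).
\]
By \eqref{concave}, a controlled change of $r$ changes this norm by a controlled factor. Suppose $U$ is convex with diameter at most $Cr$, and $|\nabla^j\phi|\le Cr^{-j}$ for $j\le k+1$. Then \eqref{concave} and the product rule give
\begin{equation}\label{product}
\norm{\phi u}_{k,\tau,r,U}\le C\norm{u}_{k,\tau,r,U}.
\end{equation}

We measure the degeneracy of $f$ at $z$ by
\[
\rho(z):=\max_{0\le j\le3}|\nabla^jf(z)|^{1/(4-j)}.
\]
We record two consequences of Taylor's theorem. On a convex set where $|\nabla^4f|\le C$,
\begin{equation}\label{slow}
\rho(z)\le C\big(\rho(w)+|z-w|\big).
\end{equation}
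For any $C^2$ map $u$,
\begin{equation}\label{interp}
|u|\le Cs^2\text{ and }|\nabla^2u|\le C\text{ on }B(z,s)\quad\Longrightarrow\quad|\nabla u(z)|\le C's.
\end{equation}

To \underline{rescale at $(z,\lambda)$} is to replace $f$ by $\lambda^{-4}f(z+\lambda\,\cdot)$, each vector-valued map $g$ by $\lambda^{-2}g(z+\lambda\,\cdot)$, and each modulus $\tau$ by $\tau(\lambda\,\cdot)$. This divides $\rho$ and all radii by $\lambda$. It preserves \eqref{hyp} and the norms above, with $k=4$ for $f$ and $k=2$ for $g$.

\section{Approximate polynomial roots}\label{sec.poly}

In this section, $n\in\{1,2\}$ and $f$ satisfies \eqref{hyp}. We need one classical result.

\begin{theorem}[Hilbert \cite{H}]\label{thm.Hilbert}
A nonnegative polynomial of degree at most four on $\R$ or $\R^2$ is a sum of three squares of polynomials of degree at most two.
\end{theorem}

\begin{lemma}\label{lem.jet}
For each $w\in\R^n$ there is a polynomial map $G^w:\R^n\to\R^3$ of degree at most two with the following properties.
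\begin{enumerate}[(A)]
\item The constant vector $\Delta G^w$ is a nonnegative multiple of $e_1=(1,0,0)$.
\item $|G^w(w)|\le C\rho(w)^2$, $|\nabla G^w(w)|\le C\rho(w)$, and $|\nabla^2G^w|\le C$.
\item $\norm{f-|G^w|^2}_{4,\sqrt\omega,\delta,B(w,\delta)}\le C$ for every $\delta>0$ with $\delta\ge\rho(w)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume $w=0$. Let $P$ be the fourth-order Taylor polynomial of $f$ at $0$, and set $\eps:=\omega(\rho(0))^{1/2}\le1$. We claim that
\begin{equation}\label{almostpos}
P(z)+C_1\eps|z|^4\ge0\quad\text{on }\R^n.
\end{equation}
If $\rho(0)=0$, then $P(z)=\lim_{t\to0}t^{-4}f(tz)\ge0$. Otherwise we rescale so that $\rho(0)=1$. The coefficients of $P$ are then bounded by $C$. For $|z|\le1/\eps$, Taylor's theorem and \eqref{concave} give
\[
P(z)\ge-C\omega(1/\eps)|z|^4\ge-C\eps|z|^4.
\]
For $|z|>1/\eps$, the value of $P(z)/|z|^4$ differs by at most $C\eps$ from its value at $z/(\eps|z|)$. This proves \eqref{almostpos}.

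By Theorem \ref{thm.Hilbert}, the left side of \eqref{almostpos} equals $|G^w|^2$ for some $G^w$ of degree at most two. A rotation of $\R^3$ gives (A). We have $|G^w(z)|\le C(\rho(0)+|z|)^2$, which gives (B). Finally,
\[
f-|G^w|^2=(f-P)-C_1\eps|z|^4,
\]
and $|\nabla^j(f-P)|\le C\delta^{4-j}\omega(\delta)$ on $B(0,\delta)$. Since $\omega\le\sqrt\omega$ and $\eps\le\omega(\delta)^{1/2}$, we obtain (C).
\end{proof}

We fix one such $G^w$ for each $w$. The next lemma says that at two sufficiently degenerate points, these arbitrary choices are compatible.

\begin{lemma}\label{lem.compatible}
Let $\delta:=|w-w'|>0$, and suppose $\rho(w),\rho(w')\le\delta\,\omega(\delta)^{1/20}$. Then
\[
|\nabla^j(G^w-G^{w'})(w)|\le C\delta^{2-j}\omega(\delta)^{1/20}\quad\text{for }j=0,1,2.
\]
\end{lemma}

\begin{proof}
After rescaling and an orthogonal change of variables, $w=0$ and $w'$ is the unit vector on the $y$-axis. Set $\eps:=\omega(1)^{1/20}$, and let $G$ be either $G^w$ or $G^{w'}$. Lemma \ref{lem.jet}(C) gives
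\begin{equation}\label{close}
\big|f-|G|^2\big|\le C\eps^{10}\quad\text{on }B(0,2).
\end{equation}
On $B(w,\eps)\cup B(w',\eps)$ we have $f\le C\eps^4$ by \eqref{slow}, and hence $|G|\le C\eps^2$. By \eqref{interp}, $|\nabla G|\le C\eps$ at both $w$ and $w'$. Since $\nabla G$ is affine, $|\partial_y\nabla G|\le C\eps$.

If $n=1$, then all coefficients of $G$ are $O(\eps)$, and we are done. If $n=2$, then all coefficients of $G-\frac12x^2\Delta G$ are $O(\eps)$. Evaluating at $(1,0)$ and using \eqref{close}, we find $\frac12|\Delta G|=f(1,0)^{1/2}+O(\eps)$. By Lemma \ref{lem.jet}(A), the coefficients of both $G^w$ and $G^{w'}$ are within $C\eps$ of those of $f(1,0)^{1/2}x^2e_1$. The lemma follows.
\end{proof}

\section{Set up and base case of the induction}\label{sec.induction}

The induction on the dimension carries a stability statement along with the existence of roots.

\begin{definition}
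Let $A\ge1$. An \underline{$A$-approximation} in dimension $n$ is a triple $(f,G,\tau)$, where $f\in C^4(B)$ is nonnegative, $G:B\to\R^3$ has continuous derivatives through order $n+6$ bounded by $A$, and $\tau$ is a modulus with $\tau(1)\le1$ and
\[
\norm{f-|G|^2}_{4,\tau,1,B}\le1 .
\]
\end{definition}

For an exponent $0<\vartheta\le1$, consider the following statements.
\begin{itemize}
\item[$\mathbf E_n(\vartheta)$:] The conclusion of Theorem \ref{thm.quant} holds in dimension $n$ with $\vartheta$ in place of $\theta$.
\item[$\mathbf S_n(\vartheta)$:] For every $A$-approximation $(f,G,\tau)$ in dimension $n$ with $\tau(1)\le c(A)$, there is a root $g$ of $f$ on $B(0,\frac14)$ with $\norm{g-G}_{2,\tau^\vartheta,1,B(0,1/4)}\le C(A)$.
\end{itemize}
We will prove the chain of implications
\begin{equation}\label{chain}
\mathbf S_0(\tfrac12)\ \Longrightarrow\ \mathbf E_1(\tfrac1{20})\ \Longrightarrow\ \mathbf S_1(\tfrac1{420})\ \Longrightarrow\ \mathbf E_2(\tfrac1{1680}).
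\end{equation}

\begin{lemma}\label{lem.base}
$\mathbf S_0(\frac12)$ holds.
\end{lemma}

\begin{proof}
In dimension zero, $f\ge0$ is a number and $G$ is a vector with $|f-|G|^2|\le\tau(1)$. Write $G=|G|e$ with $|e|=1$, and take $g:=\sqrt f\,e$. Then $|g-G|\le\tau(1)^{1/2}$.
\end{proof}

\section{Calder\'on--Zygmund balls}

\subsection{Patching roots}

\begin{lemma}\label{lem.patch}
Let $V\subset\R^n$ be open, let $r:V\to(0,\infty)$ have Lipschitz constant at most $1/10$, and set $D_z:=B(z,r(z))$. For each $z\in V$, let $g_z:D_z\to\R^N$ be a root of $f$. Then $f$ has a root $g$ on $V$, with at most $CN$ components, such that the following hold.
\begin{enumerate}[(A)]
\item Locally, each component of $g$ is a finite linear combination of components of the $g_z$, with $C^\infty$ coefficients.
\item Let $\tau$ be a modulus. Suppose maps $T_z\in C^2(D_z,\R^N)$ satisfy
\[
\norm{g_z-T_z}_{2,\tau,r(z),D_z}\le M,\qquad\norm{T_z-T_{z'}}_{2,\tau,r(z),D_z\cap D_{z'}}\le M
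\]
for all $z,z'\in V$. Then $\norm{g-T_z}_{2,\tau,r(z),V\cap D_z}\le CM$ for all $z\in V$.
\item If in (B) we have $r\le1$ and all $T_z$ are restrictions of one map $G$, then $\norm{g-G}_{2,\tau,1,V}\le CM$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a maximal family of points $z_i\in V$ for which the balls $B(z_i,r(z_i)/10)$ are disjoint. Abbreviate $r(z_i),D_{z_i},g_{z_i}$ to $r_i,D_i,g_i$. By maximality and the Lipschitz bound, the balls $B(z_i,r_i/4)$ cover $V$. Intersecting balls $D_z,D_{z'}$ have comparable radii. Comparing volumes, we see that each $D_z$ meets at most $C$ of the $D_i$. We may therefore split the indices into classes $I_1,\dots,I_L$, with $L\le C$, so that the balls $D_i$ in each class are disjoint.

Take $\psi_i\in C_c^\infty(D_i)$ with $\psi_i=1$ on $B(z_i,r_i/4)$ and $|\nabla^j\psi_i|\le Cr_i^{-j}$ for $j\le3$. Fix $\chi\in C^\infty(\R)$ with $\chi(t)=t^{-1/2}$ for $t\ge1$, and set $\phi_i:=\psi_i\cdot\chi(\sum_k\psi_k^2)$. The $\phi_i$ obey the same bounds, and $\sum\phi_i^2=1$ on $V$. On $V$ we define
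\[
\bar g:=\sum_i\phi_i^2g_i,\qquad h_\ell:=\sum_{i\in I_\ell}\phi_i\,(g_i-\bar g),\qquad g:=(\bar g,h_1,\dots,h_L).
\]
Expanding the squares gives \eqref{variance}. The terms of each $h_\ell$ have disjoint supports, so $|g|^2=f$. Conclusion (A) is clear.

For (B), fix $z$ and set $v_i:=\phi_i\,(g_i-T_z)$ on $D_z\cap D_i$, extended by zero to $D_z$. The hypotheses and \eqref{product} give $\norm{v_i}_{2,\tau,r(z),D_z}\le CM$, and at most $C$ of the $v_i$ are nonzero. On $V\cap D_z$,
\[
\bar g-T_z=\sum_i\phi_iv_i,\qquad\phi_i\,(g_i-\bar g)=v_i-\phi_i\sum_k\phi_kv_k .
\]
Another application of \eqref{product} proves (B).

For (C), the pointwise bounds follow from (B). So does the bound on the increment of $\nabla^2(g-G)$ between $z$ and $z'$, if $|z-z'|<\max\{r(z),r(z')\}$. Otherwise this increment is at most $CM(\tau(r(z))+\tau(r(z')))\le2CM\tau(|z-z'|)$.
\end{proof}

\subsection{Transition jets}

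\begin{lemma}\label{lem.transition}
Let $n\in\{1,2\}$, let $f$ satisfy \eqref{hyp}, and set $Z:=\{\rho=0\}$. There are a $1$-Lipschitz function $r:\R^n\to[0,\infty)$ and polynomial maps $T_z:\R^n\to\R^3$ $(z\in\R^n)$ of degree at most two with the following properties.
\begin{enumerate}[(A)]
\item $r$ vanishes exactly on $Z$, and $\rho(z)\ge c\,r(z)\,\omega(r(z))^{1/20}$.
\item $|T_z(z)|\le Cr(z)^2$, $|\nabla T_z(z)|\le Cr(z)$, and $|\nabla^2T_z|\le C$. For $z\notin Z$,
\[
\norm{f-|T_z|^2}_{4,\sqrt\omega,r(z),B(z,r(z))}\le C.
\]
\item If $\delta\ge|z-z'|+r(z)+r(z')$, then $|\nabla^j(T_z-T_{z'})|\le C\delta^{2-j}\omega(\delta)^{1/20}$ on $B(z,\delta)$ for $j=0,1,2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\Phi(t):=t\,\omega(t)^{1/20}$ is an increasing homeomorphism of $[0,\infty)$ with $\Phi(t)\le t$. Hence $R:=\Phi^{-1}\circ\rho$ is continuous, and $R\ge\rho$. Call $w$ a \underline{keystone} if
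\[
R(w)\le R(w')+\tfrac12|w-w'|\quad\text{for all }w'\in\R^n.
\]
Let $S$ be a maximal set of keystones subject to
\begin{equation}\label{separated}
|w-w'|\ge\max\{R(w),R(w')\}\quad\text{for distinct }w,w'\in S.
\end{equation}
We claim that
\begin{equation}\label{net}
\text{for each $z\in\R^n$ there is $w\in S$ with }R(w)+|z-w|\le4R(z).
\end{equation}
Let $w_0$ minimize $R(\cdot)+\frac12|z-\cdot|$. Then $R(w_0)+\frac12|z-w_0|\le R(z)$, and $w_0$ is a keystone by the triangle inequality. If $w_0\in S$, we are done. Otherwise, maximality provides $w\in S$ with
\[
|w-w_0|<\max\{R(w),R(w_0)\}\le R(w_0)+\tfrac12|w-w_0|.
\]
Thus $|w-w_0|$ and $R(w)$ are both at most $2R(w_0)$, and \eqref{net} follows. In particular, $Z\subset S$.

Define
\[
r(z):=\inf_{w\in S}\big(R(w)+|z-w|\big).
\]
This function is $1$-Lipschitz, and $c\rho\le r\le4R$ by \eqref{slow} and \eqref{net}. Since $\rho=\Phi(R)\ge\Phi(r/4)\ge c\,\Phi(r)$, we have (A).

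For each $z$, choose $z^\sharp\in S$ with $R(z^\sharp)+|z-z^\sharp|\le2r(z)$. For $z\in Z$ this means $z^\sharp=z$. Set $T_z:=G^{z^\sharp}$. Conclusion (B) follows from Lemma \ref{lem.jet}(B,C), with $\delta=3r(z)$.

For (C), we may assume that $w:=z^\sharp$ and $w':=(z')^\sharp$ are distinct. By \eqref{separated}, $\rho(w),\rho(w')\le\Phi(|w-w'|)$, so Lemma \ref{lem.compatible} applies. Since $|w-w'|\le2\delta$ and $B(z,\delta)\subset B(w,3\delta)$, expanding $G^w-G^{w'}$ about $w$ gives (C).
\end{proof}

\section{Local problem with a prescribed approximate root}

Throughout this section, $n\in\{1,2\}$ and we assume $\mathbf S_{n-1}(\vartheta)$.

\subsection{Lowering the dimension}

\begin{lemma}\label{lem.unit}
Let $(f,G,\tau)$ be an $A$-approximation in dimension $n$, with $\tau(1)\le c(A)$ and $\rho(0)\ge1$. Then there are $b=b(A)\in(0,\frac1{10}]$ and a root $g$ of $f$ on $B(0,b)$ with $\norm{g-G}_{2,\tau^\vartheta,1,B(0,b)}\le C(A)$.
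\end{lemma}

\begin{proof}
Set $p:=|G|^2$ and $\eta:=\tau(1)$. The derivatives of $f$ through order four are bounded by $C$ on $B$. By \eqref{concave},
\begin{equation}\label{lip}
\eta t\le2\tau(t)\le C\tau(t)^\vartheta\quad\text{for }0\le t\le2.
\end{equation}

We start from the dichotomy of Fefferman and Phong: there is $c_0=c_0(A)>0$ such that either $f(0)\ge c_0$, or $\nabla^2f(0)$ has an eigenvalue at least $c_0$. Indeed, otherwise a limit of cubic Taylor polynomials would give a polynomial $P\ne0$ of degree at most three with $P(0)=0$, $\nabla^2P(0)\le0$, and $P\ge-C|z|^4$ on $B$. The lowest nonzero homogeneous part of $P$ would have to be nonnegative, which is impossible.

Let $c_1=c_1(A)\le c_0$ be a small constant, chosen in Case II. We take $\eta$ small compared with all the constants chosen below.

\medskip\noindent\textbf{Case I: $f(0)\ge c_1$.}
On a ball $B(0,b)$ we have $f,p\ge c_1/2$. Take $g:=G\sqrt{f/p}$. The $C^3$ norm of $g-G$ is at most $C\eta$, and \eqref{lip} gives the conclusion.

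\medskip\noindent\textbf{Case II: $f(0)<c_1$.}
After a rotation, $f_{yy}(0)\ge c_0$. Choose $b_0=b_0(A)\le1/2$ so that $f_{yy},p_{yy}\ge c_0/2$ on $[-b_0,b_0]^n$. Since $f\ge0$, Taylor's theorem gives $|\nabla f(0)|\le C\sqrt{c_1}$. We can therefore choose $c_1$ and $b_1\le b_0$ so that $f_y$ and $p_y$ are negative at $(x,-b_0)$ and positive at $(x,b_0)$ whenever $|x|\le b_1$. Let $U:=\{|x|<b_1,\ |y|<b_0\}$.

For $F\in\{f,p\}$, let $Y_F(x)$ be the unique zero of $F_y(x,\cdot)$ in $(-b_0,b_0)$. For $0\le t\le1$, set $\Psi_{F,t}(x,y):=(x,(1-t)Y_F(x)+ty)$. Define
\[
m_F(x):=F(x,Y_F(x)),\qquad a_F:=\int_0^1(1-t)\,F_{yy}\circ\Psi_{F,t}\,dt,\qquad u_F:=(y-Y_F)\sqrt{a_F}.
\]
Then $a_F\ge c_0/4$, $m_F\ge0$, and Taylor's formula reads
\begin{equation}\label{morse}
F=m_F+u_F^2\quad\text{on }U.
\end{equation}
By the implicit function theorem, $Y_f$ is bounded in $C^3$ and $Y_p$ in $C^{n+5}$. Thus $u_f\in C^2$. For $n=2$ we have
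\begin{equation}\label{formulas}
Y_F'=-\frac{F_{xy}}{F_{yy}}(x,Y_F),\qquad m_F'=F_x(x,Y_F),
\end{equation}
and the second formula shows that $m_f\in C^4$. For $n=1$, $Y_F$ and $m_F$ are constants.

\begin{claim}\label{claim.morse}
$\norm{m_f-m_p}_{4,\tau,1,U}\le C$ and $\norm{u_f-u_p}_{2,\tau,1,U}\le C$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim.morse}]
For functions on $U$, possibly vector-valued, write $\tilde v\sim v$ if $v$ has controlled $C^1$ norm and $\norm{\tilde v-v}_{0,\tau,1,U}\le C$. By \eqref{lip}, the latter holds if $\tilde v-v$ has $C^1$ norm at most $C\eta$. The relation $\sim$ is preserved by averaging over a parameter. It is also preserved by substitution into a function $\Lambda$ with controlled $C^2$ norm on a convex set containing the values of $v$ and $\tilde v$. This follows from \eqref{lip} and
\[
\Lambda(\tilde v)-\Lambda(v)=(\tilde v-v)\cdot\int_0^1\nabla\Lambda\big(v+s(\tilde v-v)\big)\,ds .
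\]

Since $|p_y(x,Y_f)|\le\eta$ and $p_{yy}\ge c_0/2$, we have $|Y_f-Y_p|\le C\eta$. Then \eqref{formulas} gives $|Y_f'-Y_p'|\le C\eta$. In particular, $Y_f\sim Y_p$. Let $\partial$ be any partial derivative of order at most four, and write
\[
(\partial f)\circ\Psi_{f,t}-(\partial p)\circ\Psi_{p,t}
=\big(\partial(f-p)\big)\circ\Psi_{f,t}+\big[(\partial p)\circ\Psi_{f,t}-(\partial p)\circ\Psi_{p,t}\big].
\]
The first term has controlled $\norm{\cdot}_{0,\tau,1,U}$ norm, because $\Psi_{f,t}$ is Lipschitz. The bracket has $C^1$ norm at most $C\eta$, because $p$ is bounded in $C^6$. Hence, uniformly in $t$,
\begin{equation}\label{blocks}
(\partial f)\circ\Psi_{f,t}\sim(\partial p)\circ\Psi_{p,t}.
\end{equation}

By \eqref{formulas} and the chain rule, the derivatives of $Y_F$ of orders one to three, and those of $m_F$ of order at most four, are fixed polynomials in the functions $(\partial F)\circ\Psi_{F,0}$ and $1/(F_{yy}\circ\Psi_{F,0})$. The derivatives of $a_F$ of order at most two are integrals of fixed polynomials in $t$, $Y_F'$, $Y_F''$ and the $(\partial F)\circ\Psi_{F,t}$. Those of $u_F$ are fixed smooth functions of $y$ and of the derivatives of $Y_F$ and $a_F$ of order at most two. By \eqref{blocks}, each of these derivatives for $F=f$ is related by $\sim$ to the same derivative for $F=p$. This proves the claim.
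\end{proof}

Set $\gamma(x):=G(x,Y_p(x))$. Then $|\gamma|^2=m_p$, and $\gamma$ is bounded in $C^{n+5}$. By Claim \ref{claim.morse}, the triple $(m_f(b_1\,\cdot),\gamma(b_1\,\cdot),C\tau)$ is an $A'$-approximation in dimension $n-1$, with $A'=A'(A)$. So $\mathbf S_{n-1}(\vartheta)$ gives a root $\tilde\gamma$ of $m_f$ on $\{|x|<b_1/4\}$ with
\begin{equation}\label{lower}
\norm{\tilde\gamma-\gamma}_{2,\tau^\vartheta,1,\{|x|<b_1/4\}}\le C.
\end{equation}

Let $e$ be a unit vector orthogonal to the target spaces of $G$ and $\tilde\gamma$. By \eqref{morse}, $\tilde\gamma+u_fe$ is a root of $f$. It is close to the root $v:=\gamma+u_pe$ of $p$, and it remains to turn $v$ into $G$. We have
\[
G-\gamma=u_pW,\qquad\text{where }W:=a_p^{-1/2}\int_0^1G_y\circ\Psi_{p,t}\,dt .
\]
Put $\nu:=W-e$. Then $|\nu|\ge1$, $\nu$ is bounded in $C^3$, and $G=v+u_p\nu$. Since $|G|=|v|$,
\[
2\,v\cdot\nu=-u_p|\nu|^2
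\]
wherever $u_p\ne0$, and hence on all of $U$ by continuity. Therefore the reflection
\[
\mathcal R\xi:=\xi-2\,\frac{\xi\cdot\nu}{|\nu|^2}\,\nu
\]
satisfies $\mathcal Rv=G$, and its entries are bounded in $C^3$. Define $g:=\mathcal R(\tilde\gamma+u_fe)$. Then $|g|^2=f$, and
\[
g-G=\mathcal R\big(\tilde\gamma-\gamma+(u_f-u_p)e\big).
\]
The required estimate, with $b=b_1/5$, follows from Claim \ref{claim.morse}, \eqref{lower}, \eqref{lip} and \eqref{product}. This completes the proof of Lemma \ref{lem.unit}.
\end{proof}

\subsection{Correction away from the degenerate points}

\begin{lemma}\label{lem.local}
Let $(f,G,\tau)$ be an $A$-approximation in dimension $n$. Let $0<\kappa\le1$, and set
\[
\sigma:=\kappa^{-5}\tau,\qquad V:=\{z\in B(0,\tfrac12):\rho(z)>\kappa\}.
\]
If $\sigma(1)\le c(A)$, then $f$ has a root $g$ on $V$ with $\norm{g-G}_{2,\sigma^\vartheta,1,V}\le C(A)$.
\end{lemma}

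\begin{proof}
The function
\[
\lambda(z):=\min\Big\{\tfrac12,\ \inf_{w\in B}\big(\rho(w)+|z-w|\big)\Big\}
\]
is $1$-Lipschitz. Since $\rho\le C$ on $B$, \eqref{slow} gives $\lambda\le\rho\le C\lambda$ on $B$.

Fix $z\in V$ and write $\lambda=\lambda(z)$, so that $\kappa\le C\lambda$. By \eqref{concave}, $\tau(1)\le\tau(\lambda)/\lambda\le C\lambda^4\sigma(\lambda)$. Hence
\[
\norm{f-|G|^2}_{4,\sigma,\lambda,B(z,\lambda)}\le C.
\]
Now rescale at $(z,\lambda)$.\begin{itemize}
\item The rescaled $f$ has $\rho(0)\ge1$, and it is bounded by $C$ on $B$. By the last display, the rescaled $G$ is also bounded by $C$ on $B$.
\item The derivatives of the rescaled $G$ of orders $2,\dots,n+6$ are bounded by $A$. Its gradient is then bounded by $C$, by \eqref{interp}.
\end{itemize}
With the modulus $C\sigma(\lambda\,\cdot)$, we thus have an $A'$-approximation, where $A'=A'(A)$.

Applying Lemma \ref{lem.unit} and undoing the rescaling, we obtain a root $g_z$ of $f$ on $B(z,b\lambda)$ with $\norm{g_z-G}_{2,\sigma^\vartheta,b\lambda,B(z,b\lambda)}\le C$. The conclusion follows from Lemma \ref{lem.patch}(C), with $r(z)=b\lambda(z)$.
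\end{proof}

\section{Proof of Theorems \ref{thm.main} and \ref{thm.quant}}\label{sec.proof}

\subsection{From stability to existence}

\begin{lemma}\label{lem.SE}
Let $n\in\{1,2\}$. Then $\mathbf S_{n-1}(\vartheta)$ implies $\mathbf E_n(\theta)$ with $\theta=\min\{\frac1{20},\frac\vartheta4\}$.
\end{lemma}

\begin{proof}
Let $f$ satisfy \eqref{hyp}. Multiplying $f$ and $\omega$ by a small controlled constant $\eta_0$, we may assume $\omega\le\eta_0$. Let $Z$, $r$ and $T_z$ be as in Lemma \ref{lem.transition}. The constants in that lemma do not depend on $\eta_0$.

\paragraph{Local roots.}
Fix $z\notin Z$, write $s:=r(z)$, and rescale at $(z,s)$. By Lemma \ref{lem.transition}(B), the rescaled $f$ and $T_z$ form an $A$-approximation, with $A$ absolute and $\tau(t)=C\omega(st)^{1/2}$.

We have $r\ge s/2$ on $B(z,s/2)$. By Lemma \ref{lem.transition}(A), the rescaled $\rho$ therefore exceeds $\kappa:=c\,\omega(s)^{1/20}$ on all of $B(0,\frac12)$. For $t\le1$,
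\[
\kappa^{-5}\tau(t)=C\omega(s)^{-1/4}\omega(st)^{1/2}\le C\omega(st)^{1/4}\le C\eta_0^{1/4}.
\]
So Lemma \ref{lem.local} applies if $\eta_0$ is small enough. Undoing the rescaling, we obtain a root $g_z$ of $f$ on $D_z:=B(z,r(z)/10)$ with
\[
\norm{g_z-T_z}_{2,\omega^\theta,r(z),D_z}\le C.
\]

\paragraph{Patching.}
We apply Lemma \ref{lem.patch} on $V:=\R^n\setminus Z$ with the radius function $r/10$. Note that $D_z\subset V$. If $D_z$ meets $D_{z'}$, then $|z-z'|+r(z)+r(z')\le Cr(z)$. Hence Lemma \ref{lem.transition}(C) supplies the second hypothesis of Lemma \ref{lem.patch}(B). We obtain a root $g$ of $f$ on $V$ with
\begin{equation}\label{global}
\norm{g-T_z}_{2,\omega^\theta,r(z),D_z}\le C\quad\text{for all }z\in V.
\end{equation}

\paragraph{Extension across $Z$.}
For $j=0,1,2$, set $g^{(j)}(z):=\nabla^jg(z)$ if $z\in V$, and $g^{(j)}(z):=\nabla^jT_z(z)$ if $z\in Z$. On $Z$ we have $g^{(0)}=0$ and $f=0$, so $|g^{(0)}|^2=f$ everywhere.

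Let $a\in Z$ and $z\ne a$. Then $r(z)\le|z-a|$. By \eqref{global} and Lemma \ref{lem.transition}(C),
\[
|g^{(j)}(z)-\nabla^jT_a(z)|\le C|z-a|^{2-j}\omega(|z-a|)^\theta .
\]
Thus $g^{(0)}$ and $g^{(1)}$ are differentiable at $a$, with derivatives $g^{(1)}(a)$ and $g^{(2)}(a)$, and $g^{(2)}$ is continuous at $a$. So $g^{(0)}$ is a root of $f$ on $\R^n$, which we again call $g$. For every $z\in\R^n$,
\begin{equation}\label{hessian}
|\nabla^2g(z)-\nabla^2T_z|\le C\omega(r(z))^\theta .
\end{equation}
In particular, $|\nabla^2g|\le C$.

It remains to estimate $\nabla^2g(z)-\nabla^2g(z')$ for $z\neq z'$. If $|z-z'|<\max\{r(z),r(z')\}/10$, we use \eqref{global} and the fact that each $\nabla^2T_z$ is constant. Otherwise we use \eqref{hessian} at $z$ and $z'$, together with Lemma \ref{lem.transition}(C) for $\delta=21|z-z'|$. In both cases the bound is $C\omega(|z-z'|)^\theta$.
\end{proof}

\subsection{Stability on the line}

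\begin{lemma}\label{lem.S1}
$\mathbf S_1(\frac1{420})$ holds.
\end{lemma}

\begin{proof}
By Lemmas \ref{lem.base} and \ref{lem.SE}, we have $\mathbf S_0(\frac12)$ and $\mathbf E_1(\frac1{20})$. Let $(f,G,\tau)$ be an $A$-approximation on $(-1,1)$ with $\eta:=\tau(1)$ small. Set
\[
\vartheta:=\tfrac1{420},\qquad h:=\eta^{1/20}\le\tfrac18,\qquad\eps:=\tau(h)^\vartheta .
\]
By \eqref{concave}, $\tau(t)\ge h^{20}t$ for $t\le1$. Hence
\begin{equation}\label{short}
h\le\eps,\qquad t+\tau(t)\le C\tau(t)^{1/21}\quad\text{for }t\le2h.
\end{equation}

We construct two roots of $f$. First, apply Lemma \ref{lem.local} with $n=1$ and $\kappa=h^2$, so that $\sigma=\eta^{-1/2}\tau$. Here $\sigma(1)^{1/2}=h^5$, and $\sigma(t)^{1/2}\le\tau(t)^{1/4}$ for $t\le1$. We obtain a root $g_1$ on $V:=\{|y|<\frac12:\rho(y)>h^2\}$ with
\begin{equation}\label{first}
\norm{g_1-G}_{2,\tau^\vartheta,h,V}\le C.
\end{equation}

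Second, fix a nonnegative $\chi\in C_c^\infty(-1,1)$ equal to $1$ on $[-\frac34,\frac34]$. The function $c\chi f$ satisfies \eqref{hyp} with the modulus $\min\{1,t+\tau(t)\}$. So $\mathbf E_1(\frac1{20})$ gives a root $g_2$ of $f$ on $(-\frac34,\frac34)$. By \eqref{short}, both $u=g_2$ and $u=G$ satisfy
\begin{equation}\label{second}
|u''|\le C,\qquad|u''(y)-u''(y')|\le C\tau(|y-y'|)^\vartheta\quad\text{for }|y-y'|\le2h.
\end{equation}

Let $|y_0|<\frac14$ and $J:=(y_0-h,y_0+h)$. We claim that $f$ has a root $g_J$ on $J$ with
\begin{equation}\label{interval}
\norm{g_J-G}_{2,\tau^\vartheta,h,J}\le C.
\end{equation}
If $J\subset V$, take $g_J:=g_1$ and use \eqref{first}.

Otherwise, pick $y_1\in J$ with $\rho(y_1)\le h^2$. By \eqref{slow}, $f\le Ch^8$ within distance $h^2$ of $y_1$. Also $\big||g_2|-|G|\big|\le\eta^{1/2}=h^{10}$. Using \eqref{interp}, we find that both $u=g_2$ and $u=G$ satisfy
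\begin{equation}\label{lowjet}
|u(y_1)|\le Ch^4,\qquad|u'(y_1)|\le Ch^2.
\end{equation}
Taylor's theorem and \eqref{second} then give
\[
\big|u(y_1+h)-\tfrac12h^2u''(y_1)\big|\le C\eps h^2 .
\]
The lengths of $g_2(y_1+h)$ and $G(y_1+h)$ differ by at most $h^{10}$. Hence the lengths of $g_2''(y_1)$ and $G''(y_1)$ differ by at most $C\eps$. Choose a constant orthogonal matrix $O$ with $|Og_2''(y_1)-G''(y_1)|\le C\eps$, and take $g_J:=Og_2$. Now \eqref{interval} follows from \eqref{second} and \eqref{lowjet}.

Finally, we patch the $g_J$ by Lemma \ref{lem.patch}(C), on $(-\frac14,\frac14)$ with $r\equiv h$. This gives the root required by $\mathbf S_1(\vartheta)$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm.quant}]
Lemmas \ref{lem.base}, \ref{lem.SE} and \ref{lem.S1} establish every statement in \eqref{chain}. Since $\omega\le1$, the statement $\mathbf E_1(\frac1{20})$ implies $\mathbf E_1(\frac1{1680})$.
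\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Set $r(z):=\frac1{10}\min\{1,\operatorname{dist}(z,\R^2\setminus\Omega)\}$. For $z\in\Omega$, choose a nonnegative $\chi\in C_c^\infty(\Omega)$ equal to $1$ on $B(z,r(z))$. The function $\nabla^4(\chi f)$ is bounded and uniformly continuous, so it has a bounded concave modulus of continuity. Thus a positive multiple of $\chi f$ satisfies \eqref{hyp}. In case (B) we may take $\omega(t)=\min\{1,t^\alpha\}$.

Theorem \ref{thm.quant} gives a root of $f$ on $B(z,r(z))$, of class $C^{2,\theta\alpha}$ in case (B). The number of its components is absolute. Lemma \ref{lem.patch}(A) then gives a root on $\Omega$ of the same class.
\end{proof}

\section{Proof of Theorems \ref{thm.examples} and \ref{thm.class}}\label{sec.examples}

In this section, roots may have any finite number of components, and constants may depend on the example.

\subsection{Three variables}

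\begin{proof}[Proof of Theorem \ref{thm.examples}(A)]
Identify $\R^3$ with $\mathbb C\times\R$. Let $a(t):=e^{-1/|t|}$ for $t\ne0$, and $a(0):=0$. Define
\[
f(\zeta,t):=\begin{cases}|\zeta^2-a(t)\bar\zeta|^2&\text{for }t\ge0,\\[2pt]\big(|\zeta|^2-a(t)^2\big)^2&\text{for }t\le0.\end{cases}
\]
Each expression is $|\zeta|^4$ plus a polynomial in $\zeta,\bar\zeta$ whose coefficients vanish to infinite order at $t=0$. So $f\in C^\infty(\R^3)$, and $f\ge0$.

Suppose $g$ is a root of $f$ near $0$. Let $Q(\zeta):=\frac12\nabla_\zeta^2g(0,0)[\zeta,\zeta]$. Since $\nabla^2g$ is continuous,
\begin{equation}\label{expansion}
g(\zeta,t)=g(0,t)+\nabla_\zeta g(0,t)\,\zeta+Q(\zeta)+o(|\zeta|^2)\quad\text{as }(\zeta,t)\to0.
\end{equation}
At $t=0$ we have $|g(\zeta,0)|=|\zeta|^2$, which forces $|Q|=1$ on the unit circle.

For $t<0$, the map $g(\cdot,t)$ vanishes on the circle $|\zeta|=a(t)$. Adding \eqref{expansion} at the points $\pm a(t)\mu$, where $|\mu|=1$, we get $Q(\mu)=-\lim_{t\uparrow0}g(0,t)/a(t)^2$. So $Q$ is constant on the unit circle.

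For $t>0$, the map $g(\cdot,t)$ vanishes at $0$ and at the three points $a(t)\mu$ with $\mu^3=1$. Summing \eqref{expansion} over these three points and letting $t\downarrow0$, we get $\sum_{\mu^3=1}Q(\mu)=0$. Hence $Q=0$ on the unit circle, a contradiction.
\end{proof}

\subsection{Two variables}

Let $y_k:=4^{-k}$. Choose $\chi_k\in C_c^\infty(y_k/2,3y_k/2)$ with $0\le\chi_k\le1$ and $\chi_k=1$ on $[3y_k/4,5y_k/4]$. These functions have disjoint supports. Given an even integer $\ell$ and nonnegative functions $p_k$ on $\R^2$, set
\begin{equation}\label{insert}
f(x,y):=x^\ell+\sum_{k\ge1}\chi_k(y)\big(p_k(x,y-y_k)-x^\ell\big).
\end{equation}
Then $f\ge0$, $f(x,0)=x^\ell$, and $f(x,y_k+y)=p_k(x,y)$ for $|y|\le y_k/4$.

Part (B) follows the method of \cite{BBCP}, which rescales a nonnegative polynomial that is not a sum of squares. The point here is to use one whose leading form is a power of $x$.

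\begin{proof}[Proof of Theorem \ref{thm.examples}(B)]
Let $M(x,y):=x^6-3x^2y^2+y^4+y^2$. This is a dehomogenization of the form of Motzkin \cite{Mo}, so it is nonnegative and is not a sum of squares of polynomials. In \eqref{insert}, take $\ell=6$ and
\[
p_k(x,y):=\lambda_k^6M(x/\lambda_k,y/\lambda_k)=x^6+\lambda_k^2(y^4-3x^2y^2)+\lambda_k^4y^2 .
\]
If $\lambda_k>0$ tends to zero fast enough, then $f\in C^\infty(\R^2)$ and $\lambda_k/y_k\to0$.

Suppose $f$ has a root $g\in C^3$ near $0$. Set $G_k(x,y):=\lambda_k^{-3}g(\lambda_kx,y_k+\lambda_ky)$. On each compact set, $|G_k|^2=M$ for large $k$. Since $\nabla^3g$ is continuous at $0$, the difference between $G_k$ and its cubic Taylor polynomial at $0$ tends to zero locally uniformly. These polynomials are therefore bounded, and a subsequence converges to a polynomial root of $M$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.examples}(C)]
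Choose $K\in C^\infty(\R)$ with $K(Y)\ge3|Y|^{4/3}$ everywhere and equality for $|Y|\ge1$. By Young's inequality,
\[
p(X,Y):=X^4-4XY+K(Y)\ge0.
\]
Moreover, $p(t,t^3)=0$ for $t\ge1$. Let $0<d_k\le y_k/32$, and set $w_k:=d_k^{s/4}\le d_k$. In \eqref{insert}, take $\ell=4$ and
\[
p_k(x,y):=w_k^4\,p(x/w_k,y/d_k)=x^4-4d_k^{3s/4-1}xy+d_k^sK(y/d_k).
\]

We check that $f\in C^{m,\alpha}$ if $d_k\to0$ fast enough. The terms linear in $x$ then have a $C^\infty$ sum. For the remaining terms, note that
\[
\Big|\frac{d^j}{dy^j}\,d_k^sK(y/d_k)\Big|\le C_j\,d_k^{s-4/3}(d_k+|y|)^{4/3-j}.
\]
Let $b_k(y):=\chi_k(y)\,d_k^sK((y-y_k)/d_k)$. In the derivatives of $b_k$ through order $m+1$, each term in which $\chi_k$ is differentiated is at most $C(k)\,d_k^{s-4/3}$, and $s-4/3>\alpha$. So for small $d_k$, the $C^m$ norm of $b_k$ is at most $2^{-k}$, and
\[
|b_k^{(m)}|\le Cd_k^\alpha,\qquad|b_k^{(m+1)}|\le Cd_k^{\alpha-1},
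\]
with $C$ independent of $k$. Thus the $b_k$ are bounded in $C^{m,\alpha}$. Their supports are disjoint, so $\sum b_k\in C^{m,\alpha}$.

Suppose $f$ has a root $g\in C^{2,\beta}$ near $0$, with $1+\beta>s/4$. For $1\le t\le2$, the point $z_k(t):=(w_kt,\,y_k+d_kt^3)$ is a zero of $f$, and hence of $g$. Therefore
\[
|g_x(z_k(t))|^2=\tfrac12f_{xx}(z_k(t))=6w_k^2t^2 .
\]
On the other hand, the first-order Taylor expansion of $g_x$ at $(0,y_k)$ gives
\[
w_k^{-1}g_x(z_k(t))=\xi_k+g_{xx}(0,y_k)\,t+\xi_k't^3+O(d_k^{1+\beta}/w_k)
\]
for some vectors $\xi_k,\xi_k'$. The error tends to zero. The left side is bounded on $[1,2]$, so $\xi_k$ and $\xi_k'$ are bounded. Passing to a subsequence, we obtain vectors $\xi,\xi'$ with
\[
|\xi+g_{xx}(0)\,t+\xi't^3|^2=6t^2
\]
on $[1,2]$, and hence for all $t$. This forces $\xi=\xi'=0$ and $|g_{xx}(0)|^2=6$. But $|g(x,0)|=x^2$ gives $|g_{xx}(0)|^2=4$, a contradiction.
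\end{proof}

\subsection{Proof of Theorem \ref{thm.class}}

\begin{proof}
Clearly (A) implies (B). That (C) implies (A) is Bony's theorem \cite{B} for $n=1$, and Theorem \ref{thm.main}(A) for $(n,m)=(2,2)$.

Suppose (C) fails. If $n\ge3$, take the function in Theorem \ref{thm.examples}(A) and regard it as independent of the last $n-3$ variables. It is not a sum of squares of $C^2$ functions, so (B) fails. If $n=2$ and $m\ge3$, then (B) fails by Theorem \ref{thm.examples}(B).
\end{proof}

\begin{thebibliography}{99}

\bibitem{B} Jean-Michel Bony. Sommes de carr\'es de fonctions d\'erivables. {\em Bull. Soc. Math. France}, 133:619--639, 2005.

\bibitem{BBCP} Jean-Michel Bony, Fabrizio Broglia, Ferruccio Colombini, and Ludovico Pernazza. Nonnegative functions as squares or sums of squares. {\em J. Funct. Anal.}, 232:137--147, 2006.

\bibitem{FJL} Charles Fefferman, Fushuai Jiang, and Garving K. Luli. $C^2$ interpolation with range restriction. {\em Rev. Mat. Iberoam.}, 39, 2023.

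\bibitem{FK} Charles Fefferman and Bo'az Klartag. Fitting a $C^m$-smooth function to data. II. {\em Rev. Mat. Iberoam.}, 25:49--273, 2009.

\bibitem{FP} Charles Fefferman and Duong H. Phong. On positivity of pseudo-differential operators. {\em Proc. Nat. Acad. Sci. U.S.A.}, 75:4673--4674, 1978.

\bibitem{G} Pengfei Guan. $C^2$ a priori estimates for degenerate Monge--Amp\`ere equations. {\em Duke Math. J.}, 86:323--346, 1997.

\bibitem{H} David Hilbert. \"Uber die Darstellung definiter Formen als Summe von Formenquadraten. {\em Math. Ann.}, 32:342--350, 1888.

\bibitem{I} Arie Israel. A bounded linear extension operator for $L^{2,p}(\R^2)$. {\em Ann. of Math. (2)}, 178:183--230, 2013.

\bibitem{KS} Lyudmila Korobenko and Eric Sawyer. Sums of squares I: scalar functions. {\em J. Funct. Anal.}, 284, 2023.

\bibitem{M} Sullivan F. MacDonald. Sum of squares decompositions in H\"older spaces. Preprint, 2023.

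\bibitem{MBR} Ulysse Marteau-Ferey, Francis Bach, and Alessandro Rudi. Second order conditions to decompose smooth functions as sums of squares. {\em SIAM J. Optim.}, 34, 2024.

\bibitem{Mo} Theodore S. Motzkin. The arithmetic-geometric inequality. In {\em Inequalities}, pages 205--224. Academic Press, New York, 1967.

\bibitem{T} Daniel Tataru. On the Fefferman--Phong inequality and related problems. {\em Comm. Partial Differential Equations}, 27:2101--2138, 2002.

\end{thebibliography}

\end{document}
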